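\documentclass[12pt,leqno]{article}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm,geometry}

\swapnumbers
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{examples}[definition]{Examples}
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}

\newcommand{\LM}{\operatorname{LM}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\ini}{\operatorname{in}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathcal{M}}

\begin{document}
\title{Finiteness and Polyhedral Variation of de Rham Cohomology
in Residue Characteristic Zero}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a holonomic $\mathcal D$-module on a smooth quasi-compact and
quasi-separated rigid space has finite-dimensional de Rham cohomology over
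every complete non-archimedean field of residue characteristic zero. We show
that the cohomology of the domains $|f_1|\le e^{u_1},\dots,|f_m|\le e^{u_m}$
is governed by finitely many hyperplanes when $u$ ranges over a compact set.
We deduce that overconvergent de Rham cohomology with coefficients in an
arbitrary integrable connection is finite-dimensional and agrees with
convergent cohomology, in every dimension. We also obtain finiteness on tubes
and the constructibility of tropical direct images. Earlier results for general
coefficients concern curves or, in the case of the first statement, discretely
valued fields.
\end{abstract}

\section{Introduction}

\quad In 1972 J.~Bernstein showed that a holonomic module over the Weyl algebra
of a field of characteristic zero has finite-dimensional de Rham cohomology
(Bernstein~\cite{Bern}, Bj\"ork~\cite{Bj}). It follows that every integrable
connection on a smooth algebraic variety has finite-dimensional cohomology,
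however irregular it is at infinity. We refer to the corresponding question on
non-archimedean analytic spaces as the \textbf{finiteness problem}.

\quad Over a $p$-adic field one has to use overconvergent functions and to
exclude Liouville exponents, even on an annulus. For constant coefficients the
overconvergent theory is finite in all dimensions
(Gro\ss e-Kl\"onne~\cite{GK2}). If the residue field has characteristic zero,
there are no Liouville numbers, and one may ask for finiteness with no
condition on the coefficients. The following is known:
\begin{enumerate}
\item On a \textbf{curve}, the radius of convergence of a connection is
continuous (Baldassarri~\cite{Ba}), and all its radii are controlled by a
locally finite graph (Pulita~\cite{Pu}, Poineau \& Pulita~\cite{PP2},
Kedlaya~\cite{Ke}). This leads to finiteness theorems and index formulas for
curves over arbitrary complete fields of characteristic zero
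(Poineau \& Pulita~\cite{PP}).
\item In \textbf{higher dimension}, holonomic $\mathcal D$-modules on smooth
quasi-compact and quasi-separated rigid spaces have finite-dimensional
cohomology if the ground field is \textbf{discretely valued} of residue
characteristic zero (R\k{a}czka~\cite{Ra1,Ra2}).
\end{enumerate}

To our knowledge, two questions have remained open in dimension greater than one:
\begin{description}
\item{(a)} Does finiteness hold when the valuation is not discrete, for example
when the ground field is algebraically closed?
\item{(b)} How does the cohomology change with the domain? Finiteness on each
compact domain says nothing about limits of such domains. Thus it does not give
finiteness for overconvergent cohomology or for tubes, even over
$\mathbb C((t))$. On curves this information comes from the controlling graph.
\end{description}

We answer both questions in \textbf{this article}. Let $K$ be any complete
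non-archimedean field of residue characteristic zero, and let $\M$ be a
holonomic module on a smooth quasi-compact and quasi-separated rigid space $X$
over $K$.
\begin{description}
\item[(i)] We prove that the de Rham cohomology of $\M$ is
\textbf{finite-dimensional} (Theorem~\ref{T: Main}).
\item[(ii)] We prove that the cohomology of the domains
$X(u)=\{|f_i|\le e^{u_i}\}$ \textbf{varies polyhedrally}. On a compact set of
parameters there is a finite arrangement of hyperplanes with integer slopes,
and the restriction maps within each cell are isomorphisms
(Theorem~\ref{T: Main}). This is a cohomological form, valid in all dimensions,
of the finiteness of the controlling graph.
\item[(iii)] We show that \textbf{overconvergent cohomology} is
finite-dimensional and equal to convergent cohomology
(Corollary~\ref{C: Dagger}), that the cohomology of \textbf{tubes} is
finite-dimensional (Corollary~\ref{C: Tubes}), and that \textbf{tropical direct
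images} of de Rham complexes are constructible (Corollary~\ref{C: Tropical}).
\end{description}

The plan of embedding in a polydisc and reducing to Bernstein's theorem over the
residue field is due to R\k{a}czka~\cite{Ra1,Ra2}. In place of a uniformizer we
use a division theorem, of the kind known for commutative Tate algebras
(Caruso, Vaccon \& Verron~\cite{CVV}). Resolutions adapted to a weight come from
the algorithmic theory of algebraic $\mathcal D$-modules
(Oaku \& Takayama~\cite{OT}). Our arrangement is related to the Gr\"obner fans of
Assi, Castro-Jim\'enez \& Granger~\cite{ACG} and Vaccon \& Verron~\cite{VV}. We
obtain it by a compactness argument with ultrafilters, in the spirit of
Sikora's construction of universal Gr\"obner bases~\cite{Si}.

Section~\ref{S: Modules} reduces the problem to a polydisc.
Sections~\ref{S: Division}--\ref{S: Resolutions} are algebraic and need little
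rigid geometry. A reader interested mainly in differential equations may accept
Theorem~\ref{T: Adapted} and pass from Section~\ref{S: Modules} to
Section~\ref{S: Solution}. Radii of convergence are not used.

\section{Holonomic Modules and de Rham Complexes}\label{S: Modules}

\quad In this section we fix the terminology and replace the de Rham complex by
a complex of Banach spaces. Throughout, $K$ is complete for a non-trivial
non-archimedean absolute value, and its residue field $k$ has
\textbf{characteristic zero}. We use Berkovich's analytic domains~\cite{Be}, so
that all positive radii are allowed. Vectors in $\R^m$ are compared
coordinatewise.

\begin{definition}[Modules, Domains, Arrangements]\label{D: Basic}
Let $X$ be a smooth, quasi-compact and quasi-separated rigid space over $K$ of
pure dimension $d$.
\begin{enumerate}
\item $\mathcal D_X$ is the sheaf of differential operators of finite order. A
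locally finitely presented left $\mathcal D_X$-module $\M$ is
\textbf{holonomic} if its characteristic variety, an analytic subset of $T^*X$,
has dimension at most $d$ (see Mebkhout \& Narv\'aez-Macarro~\cite{MN}). Vector
bundles with integrable connection are holonomic.
\item For an analytic domain $Y\subseteq X$, the \textbf{de Rham cohomology}
$H^q(Y,\M)$ is the hypercohomology of $\Omega^\bullet\otimes\M$ on $Y$.
\item Given $f_1,\dots,f_m\in\mathcal O(X)$ and $u\in\R^m$, we let
\[
X(u)=\{p\in X: |f_i(p)|\le e^{u_i},\ i=1,\dots,m\}.
\]
\item An \textbf{arrangement} in $\R^m$ is a finite set of functions
$\langle u,\alpha\rangle+c$ with $\alpha\in\Z^m$ and $c\in\R$. Two points lie
in the same \textbf{cell} if each of these functions has the same sign
($+$, $-$ or $0$) at both.
\end{enumerate}
\end{definition}

\begin{definition}[Polydiscs]
For $u\in\R^n$, let $B(u)$ be the polydisc $|x_i|\le e^{u_i}$ and let $T(u)$ be
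its algebra of functions. Let $D(u)=T(u)[\partial_1,\dots,\partial_n]$. We regard
$T(u)=D(u)/\sum\partial_iD(u)$ as a \textbf{right} $D(u)$-module, so that
\[
g\cdot x^\alpha\partial^\beta=(-\partial)^\beta(gx^\alpha).
\]
We reserve the letter $\rho$ for a vector in $(\log|K^*|)^n$. If $M$ is a
$D(\rho)$-module and $u\le\rho$, we write $M(u)=T(u)\otimes_{T(\rho)}M$.
\end{definition}

The ring $D(\rho)$ is noetherian. The map $T(\rho)\to T(u)$ is flat and has
dense image, since $B(u)$ is a Weierstrass domain in $B(\rho)$.

\begin{lemma}[Banach Complexes]\label{L: Banach}
Let $F_\bullet$ be a resolution of $M$ by free $D(\rho)$-modules of finite rank,
and let $C_\bullet(u)=T(u)\otimes_{D(\rho)}F_\bullet$ for $u\le\rho$. Then
$H^{n-q}(B(u),M)=H_q(C_\bullet(u))$, compatibly with restriction. In particular,
$H_q(C_\bullet(u))=0$ for $q>n$.
\end{lemma}
\begin{proof}
A good filtration writes $M$ as an increasing union of finite $T(\rho)$-modules.
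By Tate's acyclicity theorem, the hypercohomology is therefore computed by
global sections. These form the Koszul complex of $\partial_1,\dots,\partial_n$
on $M(u)$, whose cohomology in degree $n-q$ is
$\operatorname{Tor}_q^{D(u)}(T(u),M(u))$. By flatness, $F_\bullet(u)$ is a free
resolution of $M(u)$, and the lemma follows.
\end{proof}

\begin{lemma}[Closed Embeddings]\label{L: Embedding}
Suppose that $X$ is affinoid, that $\Omega^1_X$ has a basis $dt_1,\dots,dt_d$,
and that $\M$ is given by a finitely generated holonomic module $M_X$. Let
$Q\subset\R^m$ be compact. Then there are $n$, $\rho$ and a holonomic
$D(\rho)$-module $M$ such that, for all $u\in Q$, we have $(0,u)\le\rho$ and
\[
H^q(X(u),\M)\cong H^{q+n-d}(B(0,u),M),
\]
compatibly with restriction.
\end{lemma}
\begin{proof}
Rescale the $t_j$, complete them to affinoid generators $x_1,\dots,x_{n-m}$ of
$\mathcal O(X)$, and append $f_1,\dots,f_m$. This embeds $X$ as a closed
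subspace of $B(\rho)$, where the first $n-m$ entries of $\rho$ are zero and the
others are large. We have $X(u)=X\cap B(0,u)$.

Let $M$ be the usual direct image of $M_X$. Explicitly,
$M=M_X[\partial_{d+1},\dots,\partial_n]$. Functions act on $M_X\subseteq M$ by
restriction to $X$, and
\[
\partial_j y=\frac{\partial}{\partial t_j}\,y
-\sum_{l>d}\partial_l\Big(\frac{\partial x_l}{\partial t_j}\,y\Big),
\qquad y\in M_X,\quad j\le d.
\]
The construction commutes with restriction to $B(0,u)$. For the natural good
filtration $\gr M=(\gr M_X)[\xi_{d+1},\dots,\xi_n]$, so $M$ is holonomic. The
Koszul complex of $\partial_{d+1},\dots,\partial_n$ on $M$ resolves the quotient
$M_X$, and $\partial_j$ acts on this quotient as $\partial/\partial t_j$ for
$j\le d$. This gives the isomorphism.
\end{proof}

If $L$ is a complete extension of $K$, then $T(\rho)\widehat\otimes L$ is flat
over $T(\rho)$. Hence the extension of $M$ to $L$ is holonomic, and its complex
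in Lemma~\ref{L: Banach} is $C_\bullet(u)\widehat\otimes L$.

\begin{lemma}[Extension of Scalars]\label{L: Scalars}
Write $C=C_\bullet(u)$. If all $H_q(C\widehat\otimes L)$ are finite-dimensional
over $L$, then the natural maps $H_q(C)\otimes_KL\to H_q(C\widehat\otimes L)$
are bijective.
\end{lemma}
\begin{proof}
In a Banach space of countable type every closed subspace has a closed
complement (Bosch, G\"untzer \& Remmert~\cite{BGR}, \S2.7). Suppose that
$\sum z_i\otimes\lambda_i=dy$, where the $z_i$ are cycles of $C$ and the
$\lambda_i\in L$ are linearly independent over $K$. Then
$y\in C\widehat\otimes L_0$ for a closed $K$-subspace $L_0\subseteq L$ of
countable type which contains the $\lambda_i$. Choose bounded functionals on
$L_0$ dual to the $\lambda_i$. Applying them shows that each $z_i$ is a
boundary. So the maps are injective, and the $H_q(C)$ are finite-dimensional.

By the open mapping theorem the differentials of $C$ now have closed images.
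Thus $C$ is the topological direct sum of its homology and a complex with a
bounded contraction. This decomposition survives $\widehat\otimes L$.
\end{proof}

Every $K$ has a complete extension whose absolute value takes all positive real
values. \textbf{In Sections~\ref{S: Division}--\ref{S: Resolutions} and in
Lemma~\ref{L: Finite Model} we assume that $|K^*|=\R_{>0}$.} Since $k$ has
characteristic zero, Hensel's lemma gives a subfield of the valuation ring which
maps onto $k$. We fix one and write $k\subset K$.

\section{Division in the Rees Algebra}\label{S: Division}

\quad We now work on the unit polydisc and write $T=T(0)$. The ring $D(0)$ is
not complete, but the graded pieces of its Rees algebra are. This allows us to
divide.

\begin{definition}[Rees Algebra and Leading Monomials]\label{D: Rees}
\begin{enumerate}
\item The \textbf{Rees algebra} is $R=T[\xi_1,\dots,\xi_n,h]$. Here $h$ is
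central, the $\xi_i$ commute, and $\xi_ig=g\xi_i+h\,\partial g/\partial x_i$ for
$g\in T$. It is graded by $\deg T=0$ and $\deg\xi_i=\deg h=1$, and
$R/(h-1)=D(0)$.
\item Let $F$ be a graded free left $R$-module with a finite homogeneous basis
$(e_l)$. Its \textbf{monomials} are the elements
$\mu=x^\alpha\xi^\beta h^ce_l$. For $0<\eta\le1$ we put $\|\mu\|_\eta=\eta^c$ and
$\|\sum a_\mu\mu\|_\eta=\max|a_\mu|\,\|\mu\|_\eta$. Each graded piece $F_j$ is a
Banach space.
\item The order $\prec^{+}$ compares monomials first by degree, then by $c$,
then by $|\alpha|$, and then lexicographically by $(l,\alpha,\beta)$. The order
$\prec^-$ is defined in the same way with $-c$ in place of $c$. Both are
well-orders. A pair $(\eta,\prec^\pm)$ is \textbf{admissible} unless it is
$(1,\prec^+)$.
\item Fix an admissible pair. The \textbf{leading monomial} $\LM(y)$ of a
homogeneous $y\ne0$ is the greatest monomial among the finitely many terms of
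$y$ of maximal norm. For a graded submodule $N\subseteq F$, we denote by $E(N)$
the set of all $\LM(y)$ with $y\in N$.
\end{enumerate}
\end{definition}

Let $m$ be a monomial of $R$, and let $m*\mu$ denote its product with $\mu$
computed as if the variables commuted. The actual product $m\mu$ is $m*\mu$ plus
an integer combination of monomials in which some factors $x_i\xi_i$ have been
replaced by $h$. If $\eta<1$, these corrections have norm at most
$\eta\|m*\mu\|_\eta$. If $\eta=1$, they are smaller than $m*\mu$ for $\prec^-$.
Hence $\LM(my)=m*\LM(y)$ for every admissible pair. By Dickson's lemma, $E(N)$ is
generated under $*$ by finitely many monomials.

\begin{lemma}[Division]\label{L: Division}
Fix an admissible pair. Let $g_1,\dots,g_s\in F$ be non-zero and homogeneous,
and let $E$ be the set of monomials generated by the $\LM(g_i)$. Then:
\begin{description}
\item[(i)] Every $y\in F_j$ can be written as $y=\sum a_ig_i+r$, where the
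$a_i\in R$ are homogeneous, $\|a_i\|_\eta\|g_i\|_\eta\le\|y\|_\eta$, and
$r\in F_j$ involves no monomial of $E$. This can be done so that $\LM(y)\in E$
whenever $r=0$ and $y\neq0$.
\item[(ii)] Suppose that the $g_i$ lie in a graded submodule $N$. Then $E(N)=E$
if and only if every non-zero homogeneous element of $N$ involves a monomial
of $E$.
\end{description}
\end{lemma}
\begin{proof}
(i) We may assume that $\LM(g_i)$ has coefficient $1$ in $g_i$. For each
$\mu\in E$ choose one representation $\mu=m*\LM(g_i)$ and put $b_\mu=mg_i$. For
$\mu\notin E$ put $b_\mu=\mu$. By the description of products above,
\[
b_\mu=\mu+b'_\mu+b''_\mu .
\]
Here $b'_\mu$ is a finite combination of monomials smaller than $\mu$ with
$\|b'_\mu\|_\eta\le\|\mu\|_\eta$, and $\|b''_\mu\|_\eta\le\kappa\|\mu\|_\eta$.
The constant $\kappa<1$ is independent of $\mu$, because the norms of the terms
of each $g_i$ tend to zero.

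By induction along the well-order, the linear map $\mu\mapsto\mu+b'_\mu$ is
bijective on finite sums, and its inverse has norm at most $1$. So it extends to
an isometric automorphism of $F_j$. The map $\mu\mapsto b_\mu$ differs from it by
an operator of norm at most $\kappa$, and is therefore an isometric automorphism
too. Write $y=\sum a_\mu b_\mu$ and collect the multiples of each $g_i$. The last
assertion holds because $\LM(\sum a_\mu b_\mu)=\LM(\sum a_\mu\mu)$.

(ii) The condition is clearly necessary. If it holds and $y\in N$, then the
remainder $r$ lies in $N$ and must vanish. So $\LM(y)\in E$.
\end{proof}

\begin{definition}[Reduction]
Take $\eta=1$, and let $\widetilde R=k[x][\xi,h]\subset R$. If $\|y\|_1\le1$, we
obtain $\widetilde y\in\widetilde F=\bigoplus\widetilde Re_l$ by reducing the
coefficients of $y$. The \textbf{reduction} of a graded submodule $N\subseteq F$
is the graded $\widetilde R$-module
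$\widetilde N=\{\widetilde y: y\in N,\ \|y\|_1\le1\}$.
\end{definition}

\begin{lemma}[Lifting of Relations]\label{L: Lifting}
Let $\varphi:F'\to F$ be a graded map of free modules which sends the basis of
$F'$ to elements of $N$ of norm at most $1$. Suppose that the image of
$\widetilde\varphi$ is $\widetilde N$. Then the reduction of $\ker\varphi$ is
$\ker\widetilde\varphi$.
\end{lemma}
\begin{proof}
We use the pair $(1,\prec^-)$. The leading monomial of an element of norm $1$
depends only on its reduction. So $E(N)$ is generated by the leading monomials
of elements $g_i=\varphi(v_i)$ with $\|v_i\|_1\le1$ and $\|g_i\|_1=1$. By
Lemma~\ref{L: Division}, every homogeneous $y\in N$ equals $\varphi(v)$ for some
$v$ with $\|v\|_1\le\|y\|_1$.

Let $a\in\ker\widetilde\varphi$ be homogeneous, and view it as an element of
$F'$. Then $\|\varphi(a)\|_1<1$, so $\varphi(a)=\varphi(v)$ with $\|v\|_1<1$. The
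element $a-v\in\ker\varphi$ reduces to $a$. The other inclusion is clear.
\end{proof}

\section{The Dimension of the Reduction}\label{S: Dimension}

\quad The aim of this section is to show that reduction preserves holonomicity.
The difficulty is that the terms of lower order of an operator may have larger
norm than its principal symbol, and then the reduction forgets the symbol. This
does not happen for $\|\cdot\|_\eta$ with small $\eta$. We therefore move $\eta$
from $0$ to $1$, as in a Gr\"obner walk (Collart, Kalkbrener \& Mall~\cite{CKM}).

Let $M$ be a holonomic $D(0)$-module with generators $y_l$. Let $M_j$ be the
space obtained from the $y_l$ by operators of order at most $j$. The
\textbf{Rees module} $\bigoplus M_jh^j$ has the form $F/N$, where the basis of
$F$ is in degree zero. The element $h$ acts injectively on $F/N$, and
$F/(N+hF)=\gr M$.

\begin{theorem}[Growth of the Reduction]\label{T: Growth}
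The monomials with $|\alpha|+|\beta|+c\le t$ span a subspace of
$\widetilde F/\widetilde N$ of dimension $O(t^{n+1})$.
\end{theorem}
\begin{proof}
For an admissible pair, let $\delta(\eta,\prec)$ be the Krull dimension of the
quotient by the monomial module $E(N)$, taken over the commutative polynomial
ring in $x,\xi,h$. The number of monomials outside $E(N)$ with
$|\alpha|+|\beta|+c\le t$ is $O(t^{\delta(\eta,\prec)})$.

{\bf Step 1.} We show that $\delta(\eta,\prec^-)\le n+1$ for small $\eta$. Let
$\overline N$ be the image of $N$ in the free $T[\xi]$-module $F/hF$, and let
$\overline E$ be its set of leading monomials. Thus $\overline E$ is the initial
module of the reduction of $\overline N$.

Let $J\subseteq T[\xi]$ be the annihilator of $\gr M$, and let $J'$ be the ideal
it generates in the Tate algebra $K\langle x,\xi\rangle$. Since $J$ is dense in
$J'$, they have the same reduction $\widetilde J\subseteq k[x,\xi]$. Noether
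normalization for affinoid algebras (\cite{BGR}, \S\S6.1.2, 6.3) and
holonomicity give
\[
\dim k[x,\xi]/\widetilde J=\dim K\langle x,\xi\rangle/J'\le n .
\]
The reduction of $\overline N$ contains all $\widetilde Je_l$. So the quotient
by $\overline E$ has dimension at most $n$.

Choose homogeneous $g_1,\dots,g_s\in N$ whose images in $F/hF$ have leading
monomials generating $\overline E$. For small $\eta$ these are also the leading
monomials of the $g_i$, and they generate $E=\bigcup_ch^c\overline E$. A non-zero
homogeneous $y\in N$ has the form $h^cy'$ with $y'\notin hF$. We have $y'\in N$,
because $h$ is injective on $F/N$. Hence $y'$ involves a monomial of
$\overline E$, and $y$ involves a monomial of $E$. By Lemma~\ref{L: Division},
$E(N)=E$, as required.

{\bf Step 2.} We show that $\delta(\eta,\prec^+)=\delta(\eta,\prec^-)$ for
$\eta<1$. Choose $\pi\in K$ with $|\pi|=\eta$. The elements $x_i$, $\xi_i$ and
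$h/\pi$ have norm $1$ and commute modulo elements of smaller norm. So the
reduction of $N$ for $\|\cdot\|_\eta$ is a submodule of a free module over a
commutative polynomial ring. The two sets $E(N)$ are its initial modules for two
monomial orders. Both numbers are therefore equal to the Krull dimension of the
quotient by this submodule.

{\bf Step 3.} Fix an admissible pair $(\eta,\prec^-)$, and choose $g_i\in N$
whose leading monomials generate $E(N)$. Let $\eta'<\eta$ be close to $\eta$.
Only finitely many exponents $c$ occur in $g_i$. Hence its terms of maximal
$\eta'$-norm are those terms of maximal $\eta$-norm which have the least $c$.
So $\LM(g_i)$ is the same for $(\eta',\prec^-)$ as for $(\eta,\prec^-)$. The
condition in part (ii) of Lemma~\ref{L: Division} does not involve the norm, so
$E(N)$ is the same as well. The same argument applies to $\prec^+$ when $\eta<1$
and $\eta'>\eta$ is close to $\eta$.

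By Step 2, $\delta(\eta,\prec^-)$ is thus locally constant on $(0,1]$. By Step 1,
$\delta(1,\prec^-)\le n+1$.

{\bf Step 4.} Take the pair $(1,\prec^-)$. Choose homogeneous
$\widetilde g_i\in\widetilde N$ whose leading monomials generate $E(N)$. Give a
monomial the size $|\alpha|+b|\beta|+c$, where $b$ is a large integer. Among the
monomials of $\widetilde g_i$, the leading one has the greatest $|\beta|$ and,
subject to this, the greatest $|\alpha|$. So it has maximal size. Replacing
$x_i\xi_i$ by $h$ lowers the size. Division by the $\widetilde g_i$ terminates,
since $\prec^-$ is a well-order, and it never raises the size. Hence the
monomials of size at most $t$ are spanned, modulo $\widetilde N$, by the
monomials outside $E(N)$ of size at most $t$. There are $O(t^{n+1})$ of these.
\end{proof}

\section{Resolutions Adapted to a Weight}\label{S: Resolutions}

\quad Here we construct a resolution which describes a holonomic module on
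polydiscs close to the unit polydisc in a given direction. The direction is a
homomorphism $\omega:\Z^n\to\Gamma$ into a totally ordered abelian group. In the
next section $\Gamma$ will be an ultrapower of $\R$.

Let $A_n=k[x][\partial]$ be the Weyl algebra. Recall that a finitely generated
$A_n$-module is \textbf{holonomic} if the operators $x^\alpha\partial^\beta$ with
$|\alpha|+|\beta|\le t$, applied to its generators, span a space of dimension
$O(t^n)$.

\begin{definition}[Weights and Shifts]
Suppose that each basis vector $e$ of a complex of free modules has been given a
\textbf{weight} $\wt(e)\in\Z^n$. The \textbf{terms} of the differential $d$ are
the summands $ax^\alpha\partial^\beta e$, $a\in K^*$, of the elements $d(e')$.
The \textbf{shift} of such a term is $\alpha-\beta+\wt(e)-\wt(e')$.
\end{definition}

\begin{theorem}[Adapted Resolutions]\label{T: Adapted}
Let $\rho\ge0$, let $M$ be a holonomic $D(\rho)$-module, and let
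$\omega:\Z^n\to\Gamma$ be as above. Then $M$ has a resolution by free
$D(\rho)$-modules of finite rank, with weighted bases, whose differential is a
sum $d=d^\omega+d'+d''$ such that:
\begin{description}
\item[(i)] $d^\omega$ has entries in $A_n$, and $\omega(s)=0$ for the shift $s$
of each of its terms. The matrices $d^\omega$ form a free resolution of a
holonomic $A_n$-module $M_\omega$.
\item[(ii)] $d'$ has entries in $A_n$, and $\omega(s)<0$ for the shift $s$ of
each of its terms.
\item[(iii)] The coefficient $a$ of each term of $d''$ satisfies $|a|<1$.
\end{description}
\end{theorem}
\begin{proof}
{\bf Step 1.} We adjoin a central variable $z$ to $\widetilde R$ and assign
bidegrees and weights as follows, where $\epsilon_i$ is the $i$-th unit vector:
\[
\begin{array}{c|cccc}
 & x_i&\xi_i&h&z\\ \hline
\text{bidegree}&(0,1)&(1,0)&(1,1)&(0,1)\\
\text{weight}&\epsilon_i&-\epsilon_i&0&0
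\end{array}
\]
The relations of the noetherian ring $\widetilde R[z]$ respect both gradings,
and each bidegree has finite dimension over $k$.

Suppose that the basis vectors of $\widetilde F$ have been given bidegrees and
weights. For a graded submodule $\widetilde N\subseteq\widetilde F$, let
$\widetilde N^z$ be the span of the bihomogeneous $G\in\widetilde F[z]$ with
$G|_{z=1}\in\widetilde N$. Let $\ini(G)$ be the sum of those terms of $G$ on
which $\omega\circ\wt$ is maximal. The elements $\ini(G)$, for bihomogeneous
$G\in\widetilde N^z$, span a submodule $\ini(\widetilde N^z)$.

{\bf Step 2.} Let $R^+=T(\rho)[\xi,h]$. Present the Rees module of $M$ as
$F_0^+/N_0^+$, where the basis has bidegree $(0,0)$ and weight $0$. Suppose that
a graded submodule $N_q^+\subseteq F_q^+$ has been constructed. Let
$N_q\subseteq F_q$ be obtained by tensoring with $T$ over $T(\rho)$. In each
degree $N_q^+$ is dense in $N_q$. So every element of $\widetilde N_q$ is the
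reduction of an element of $N_q^+$.

Choose bihomogeneous $G_i\in\widetilde N_q^z$ such that the $\ini(G_i)$ generate
$\ini(\widetilde N_q^z)$. Choose homogeneous $g_i\in N_q^+$ with reductions
$G_i|_{z=1}$. Add to this list finitely many homogeneous generators of $N_q^+$,
scaled to have norm less than $1$, and put $G_i=0$ for them.

Let $F_{q+1}^+$ be free on vectors $e'_i$. If $G_i\ne0$, we give $e'_i$ the
bidegree of $G_i$ and the weight of one term of $\ini(G_i)$. If $G_i=0$, we give
it bidegree $(\deg g_i,0)$ and weight $0$. Define three maps by
\[
\varphi(e'_i)=g_i,\qquad \Phi(e'_i)=G_i,\qquad \Phi^\omega(e'_i)=\ini(G_i),
\]
and put $N_{q+1}^+=\ker\varphi$. The image of $\varphi$ is $N_q^+$, and the
image of $\Phi^\omega$ is $\ini(\widetilde N_q^z)$.

The map $\Phi$ respects the filtration by $\omega\circ\wt$, and $\Phi^\omega$ is
its associated graded map. In each bidegree we therefore have
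\[
\dim\widetilde N_q^z\ \ge\ \operatorname{rank}\Phi\ \ge\
\operatorname{rank}\Phi^\omega=\dim\ini(\widetilde N_q^z)=\dim\widetilde N_q^z .
\]
So $\Phi$ maps onto $\widetilde N_q^z$. Also, the inclusion
$\ini(\ker\Phi)\subseteq\ker\Phi^\omega$ is an equality, by comparison of
dimensions. Setting $z=1$ shows that $\widetilde\varphi$ maps onto
$\widetilde N_q$. By flatness, $N_{q+1}$ is the kernel of $\varphi$ over $R$.
Lemma~\ref{L: Lifting} now gives $\widetilde N_{q+1}=\ker\widetilde\varphi$.
Hence $\widetilde N_{q+1}^z=\ker\Phi$ and
\[
\ini(\widetilde N_{q+1}^z)=\ker\Phi^\omega .
\]
By induction, the maps $\varphi$ resolve the Rees module of $M$, and the maps
$\Phi^\omega$ resolve $P=\widetilde F_0[z]/\ini(\widetilde N_0^z)$.

{\bf Step 3.} Setting $h=1$ is an exact operation on graded modules, since it
amounts to inverting $h$ and taking degree zero. The same is true of setting
$h=z=1$ in bigraded modules, because $(1,1)$ and $(0,1)$ form a basis of $\Z^2$.
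Let $d$, $d^\omega+d'$ and $d^\omega$ be obtained in this way from $\varphi$,
$\Phi$ and $\Phi^\omega$, respectively. All the assertions now hold, except
perhaps that $M_\omega=P/(h-1,z-1)P$ is holonomic.

Let $b(t)$ be the dimension of the subspace of $M_\omega$ spanned by the
$x^\alpha\partial^\beta e_l$ with $|\alpha|+|\beta|\le t$, where $t$ is a
positive integer. This subspace lies in the image of $P_{j,l}$ whenever
$t\le j\le2t$ and $3t\le l\le4t$. The space $P_{j,l}$ has the same dimension as
$(\widetilde F_0[z]/\widetilde N_0^z)_{j,l}$. Setting $z=1$ embeds the latter in
the part of degree $j$ of $\widetilde F_0/\widetilde N_0$, and its image is
spanned by monomials with $|\alpha|+|\beta|+c\le6t$. By Theorem~\ref{T: Growth},
\[
(t+1)^2\,b(t)\le\sum_{l=3t}^{4t}\ \sum_{j=t}^{2t}\dim P_{j,l}=O(t^{n+2}).
\]
Thus $b(t)=O(t^n)$, as required.
\end{proof}

\section{A Solution to the Finiteness Problem}\label{S: Solution}

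\quad In this section we show that one adapted resolution gives a
finite-dimensional model for the cohomology of a whole polyhedron of polydiscs.
An ultrafilter argument then shows that finitely many such polyhedra suffice.
We use \textbf{Bernstein's theorem} in the following form: if $M_\omega$ is a
holonomic $A_n$-module, then the spaces
$\operatorname{Tor}^{A_n}_q(k[x],M_\omega)$, which form its de Rham cohomology,
are finite-dimensional (Bj\"ork~\cite{Bj}, Chapter 1, \S6).

\begin{definition}[Domain of a Resolution]\label{D: Domain}
Fix a resolution as in Theorem~\ref{T: Adapted}, and consider only its
differentials $d_1,\dots,d_{n+2}$. Its \textbf{domain} $U$ is the set of
$u\le\rho$ such that:
\begin{description}
\item[(a)] $\langle u,s\rangle=0$ for all $s\in\ker\omega$;
\item[(b)] $\langle u,s\rangle<0$ for the shift $s$ of each term of $d'$;
\item[(c)] $\sup|a|\,e^{\langle u,s\rangle}<1$, where $a$ and $s$ are the
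coefficient and the shift of a term of $d''$.
\end{description}
If $\Gamma=\R$ and $\omega=\langle w,\cdot\rangle$ with $w\ge0$, we also include
the point $u=0$ in $U$.
\end{definition}

Conditions (a) and (b) amount to finitely many linear equations and
inequalities with integer coefficients. The supremum in (c) is a continuous
function of $u\le\rho$, because the entries of $d''$ lie in $D(\rho)$. It is less
than $1$ at $u=0$. So \textbf{(c) holds for all $u\le\rho$ close to $0$}.

\begin{lemma}[Finite Model]\label{L: Finite Model}
The dimensions of the spaces $H^q(B(u),M)$ are finite and bounded for $u\in U$.
If $u,u'\in U$ and $u\ge u'$, then the restriction
$H^q(B(u),M)\to H^q(B(u'),M)$ is bijective.
\end{lemma}
\begin{proof}
Let $C_\bullet(u)$ be the complex of Lemma~\ref{L: Banach}. Give
$x^\gamma e\in C_q(u)$ the weight $\gamma+\wt(e)$ and the norm
$\exp\langle u,\gamma+\wt(e)\rangle$, and take these elements as an orthogonal
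basis. A term with coefficient $a$ and shift $s$ acts with norm at most
$|a|e^{\langle u,s\rangle}$.

Let $V_q\subset C_q(u)$ be the $k$-span of the elements $x^\gamma e$. It does not
depend on $u$. The complex $(V_\bullet,d^\omega)$ is graded by $\omega\circ\wt$,
and it has finite-dimensional homology by Bernstein's theorem. Choose graded
subspaces with
\[
V_q=W_q\oplus S_q\oplus d^\omega S_{q+1},
\]
where $S_q$ is a complement of $\ker d^\omega$ and $W_q$ represents the
homology. Let $S_q(u)$ be the closed $K$-span of $S_q$ in $C_q(u)$. We claim
that, for $u\in U$ and $q\le n+1$, the map
\begin{equation}\label{E: Splitting}
(W_q\otimes_kK)\oplus S_q(u)\oplus S_{q+1}(u)\longrightarrow C_q(u),
\qquad (v,y,y')\longmapsto v+y+dy',
\end{equation}
is bijective.

Suppose first that (a)--(c) hold. By (a), the elements $x^\gamma e$ in one
graded piece of $V_q$ all have the same norm. The absolute value is trivial on
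$k$, so every homogeneous $k$-basis of $V_q$ is an orthogonal basis of $C_q(u)$.
Hence (\ref{E: Splitting}) becomes an isometric isomorphism if $d$ is replaced
by $d^\omega$. By (b) and (c), the operator $d-d^\omega$ has norm less than $1$.
The claim follows from the Neumann series.

It remains to treat $u=0$ when $\omega=\langle w,\cdot\rangle$ with $w\ge0$. The
values of $\omega\circ\wt$ on $V_q$ are then bounded below, and $d'$ lowers them
by at least a fixed positive amount. So the map
\[
W_q\oplus S_q\oplus S_{q+1}\to V_q,\qquad
(v,y,y')\mapsto v+y+(d^\omega+d')y',
\]
is bijective, because its Neumann series terminates on each element. For $u=0$
every $k$-basis of $V_q$ is an orthonormal basis of $C_q(0)$. So this map
extends to an isometric isomorphism of the completions. Since $d''$ has norm
less than $1$, the claim follows again.

The subcomplex $S_{n+2}(u)\to C_{n+1}(u)\to\dots\to C_0(u)$ has the same
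homology as $C_\bullet(u)$ in degrees $q\le n$. By (\ref{E: Splitting}), it
contains the direct sum of the acyclic complexes $S_q(u)\to dS_q(u)$,
$q\le n+2$. The quotient has the finite-dimensional terms $W_q\otimes K$. This
bounds the dimensions. Restriction maps $S_q(u)$ into $S_q(u')$ and is the
identity on $W_q$. So it induces an isomorphism between the two quotient
complexes.
\end{proof}

We return to an \textbf{arbitrary complete field $K$ of residue characteristic
zero}.

\begin{theorem}[Finiteness and Polyhedral Variation]\label{T: Main}
Let $X$ be a smooth, quasi-compact and quasi-separated rigid space over $K$. Let
$\M$ be a holonomic $\mathcal D_X$-module, let $f_1,\dots,f_m\in\mathcal O(X)$,
and let $Q\subset\R^m$ be compact. Then:
\begin{description}
\item[(i)] The spaces $H^q(X,\M)$ are finite-dimensional. The dimensions of the
spaces $H^q(X(u),\M)$ are finite and bounded for $u\in Q$.
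\item[(ii)] There is an arrangement in $\R^m$ such that the restriction maps
\[
H^q(X(u),\M)\to H^q(X(u'),\M)
\]
are bijective whenever $u\ge u'$ are points of $Q$ in the same cell.
\item[(iii)] For every $u\in\R^m$ and $w\ge0$, the restriction maps
\[
H^q(X(u+\varepsilon w),\M)\to H^q(X(u),\M)
\]
are bijective for all sufficiently small $\varepsilon>0$.
\end{description}
\end{theorem}
\begin{proof}
{\bf Step 1.} We first prove (i) and (ii) for the polydiscs $B(u)$ and a
holonomic $D(\rho)$-module $M$, where $Q$ is a compact subset of
$\{u\le\rho\}$. By Lemmas~\ref{L: Banach} and~\ref{L: Scalars} we may assume
that $|K^*|=\R_{>0}$. Call a subset of $Q$ \textbf{good} if it is the
intersection of $Q$ with a cell of some arrangement, and if the conclusions of
Lemma~\ref{L: Finite Model} hold on it.

We show that every ultrafilter $\mathcal U$ on $Q$ contains a good set. Since
$Q$ is compact, $\mathcal U$ has a limit. A rescaling of the coordinates $x_i$
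translates this limit to $0$, and then $\rho\ge0$. Let
${}^*\R=\R^Q/\mathcal U$ be the ultrapower. It is a totally ordered group. Define
\[
\omega:\Z^n\to{}^*\R,\qquad
\omega(s)=\text{the class of the function }u\mapsto\langle u,s\rangle .
\]
Thus $\omega(s)=0$ if and only if $\langle u,s\rangle=0$ on a set in
$\mathcal U$, and similarly for $\omega(s)<0$. Apply Theorem~\ref{T: Adapted} to
$\omega$. Each of the finitely many conditions in (a) and (b) of
Definition~\ref{D: Domain} holds on a set in $\mathcal U$. So do the inequalities
$|u_i|<\varepsilon$, and these imply (c) when $\varepsilon$ is small. Together
these conditions define a member of $\mathcal U$, which is good by
Lemma~\ref{L: Finite Model}.

It follows that finitely many good sets cover $Q$. Otherwise the complements of
the good sets would have the finite intersection property, and an ultrafilter
containing all of them would contain no good set. The finite cover gives (i).
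The union of the corresponding arrangements gives (ii).

{\bf Step 2.} To prove (iii) for polydiscs, suppose that
$u+\varepsilon w\le\rho$ for small $\varepsilon$. Extend $K$ as before, translate
$u$ to $0$, and apply Theorem~\ref{T: Adapted} with
$\omega=\langle w,\cdot\rangle$. The domain of the resolution contains $0$, and
it contains $\varepsilon w$ for all small $\varepsilon>0$. Now use
Lemma~\ref{L: Finite Model}.

{\bf Step 3.} By Lemma~\ref{L: Embedding}, the theorem holds for every affinoid
of the kind considered there. Any $X$ has a finite admissible cover by such
affinoids $X_i$. If $X$ is separated, their intersections are of the same kind.
The spectral sequence
\[
\bigoplus_{i_0<\dots<i_p}H^q\big((X_{i_0}\cap\dots\cap X_{i_p})(u),\M\big)
\ \Longrightarrow\ H^{p+q}(X(u),\M)
\]
has finitely many terms and is compatible with restriction. This gives
(i)--(iii) for $X$, where for (ii) we take the union of the arrangements of all
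the intersections. If $X$ is only quasi-separated, the intersections are
separated and quasi-compact, and we apply the spectral sequence once more. The
first assertion of (i) is the case $m=0$.
\end{proof}

\section{Overconvergent Cohomology, Tubes and Tropical Direct Images}

\quad We apply Theorem~\ref{T: Main} to three constructions which involve limits
of compact domains. For dagger spaces we refer to Gro\ss e-Kl\"onne~\cite{GK1}.

\begin{corollary}[Overconvergent Cohomology]\label{C: Dagger}
Let $Y$ be a smooth, quasi-compact and separated dagger space over $K$, and let
$\mathcal E$ be a vector bundle with integrable connection on $Y$. Let $Y'$ and
$\mathcal E'$ be the associated rigid space and bundle. Then the natural maps
\[
H^q_{\mathrm{dR}}(Y,\mathcal E)\to H^q(Y',\mathcal E')
\]
are isomorphisms of finite-dimensional spaces.
\end{corollary}
\begin{proof}
By the spectral sequence of a finite affinoid cover, we may assume that $Y$ is
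affinoid. Then $Y$ and $\mathcal E$ come from a smooth closed subspace $X$ of a
polydisc of radius greater than $1$ and an integrable connection on $X$. Take
the coordinates as the functions $f_i$. We have $Y'=X(0)$, and the de Rham
complex of $Y$ is the direct limit of those of
$X(\varepsilon,\dots,\varepsilon)$ as $\varepsilon\downarrow0$. Parts (i) and
(iii) of Theorem~\ref{T: Main} apply.
\end{proof}

\begin{corollary}[Tubes]\label{C: Tubes}
Let $X$, $\M$ and the $f_i$ be as in Theorem~\ref{T: Main}. Let $Y$ be obtained
from $X(u)$ by making some of the defining inequalities strict. Then the spaces
$H^q(Y,\M)$ are finite-dimensional. The same holds if $Y$ is the tube over a
closed subset of the special fibre of a formal model of $X$.
\end{corollary}
\begin{proof}
Let $w_i=1$ for the strict inequalities and $w_i=0$ for the others. Then $Y$ is
the admissible increasing union of the domains $X(u-w/j)$, $j\ge1$. For large
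$j$ the points $u-w/j$ lie in a single cell. So the inverse systems
$H^q(X(u-w/j),\M)$ are eventually constant. Their $\varprojlim^1$ vanishes, and
$H^q(Y,\M)$ is their limit.

Over an affine open subset of the model, a tube is given by finitely many
inequalities $|f_i|<1$. The last statement thus follows as in Step 3 of the
proof of Theorem~\ref{T: Main}.
\end{proof}

\begin{corollary}[Constructibility]\label{C: Tropical}
Let $X$ and $\M$ be as in Theorem~\ref{T: Main}, and let $f_1,\dots,f_m$ be
invertible functions on $X$. Let $\tau=(\log|f_1|,\dots,\log|f_m|)$, and let
$\mathcal H^q$ be the sheaf on $\R^m$ associated with
$V\mapsto H^q(\tau^{-1}(V),\M)$. Then $\mathcal H^q$ has finite-dimensional
stalks, and it is locally constant on each cell of some arrangement.
\end{corollary}
\begin{proof}
The image of $\tau$ is compact, so it suffices to work in a large cube. Let
$I(p,\varepsilon)$ be the closed cube with centre $p$ and half-side
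$\varepsilon$. Its preimage is the domain $X(u)$ for the $2m$ functions $f_i$ and
$1/f_i$, with parameters $p_i+\varepsilon$ and $-p_i+\varepsilon$. Pull back the
arrangement of Theorem~\ref{T: Main} to functions $a_l(p)+b_l\varepsilon$. We
claim that the functions $a_l$ form the required arrangement.

Let $p$ lie in a cell $\sigma$ of the $a_l$. For a sufficiently small
$\varepsilon_0>0$, the signs of $a_l(p')+b_l\varepsilon$ are constant for
$p'\in\sigma\cap I(p,\varepsilon_0)$ and $0<\varepsilon\le\varepsilon_0$. Let
$p'\in\sigma$ be interior to $I(p,\varepsilon_0)$. By part (ii) of
Theorem~\ref{T: Main}, restriction from $\tau^{-1}I(p,\varepsilon_0)$ to
$\tau^{-1}I(p',\varepsilon)$ is bijective on cohomology for all small
$\varepsilon$. Hence the finite-dimensional space
$H^q(\tau^{-1}I(p,\varepsilon_0),\M)$ maps bijectively onto the stalk of
$\mathcal H^q$ at every such $p'$. So $\mathcal H^q$ is constant on $\sigma$
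near $p$.
\end{proof}

\begin{examples}[The Role of the Hypotheses]
\begin{enumerate}
\item Consider the operator $\partial-x$ on the disc $B(u)$. For $u<0$ the unit
$\exp(x^2/2)$ trivializes it, so $\dim H^0=1$ and $H^1=0$. For $u\ge0$ we have
$H^0=0$ and $\dim H^1=1$. Thus jumps do occur, and part (iii) of
Theorem~\ref{T: Main} fails for $w<0$.
\item Let $g$ be an unbounded analytic function on the open unit disc with
infinitely many zeros. For $u<0$ close to $0$, the operator $\partial+g$ on
$T(u)$ is a small perturbation of multiplication by $g$. So $\dim H^1$ is the
number of zeros of $g$ in $B(u)$, and it is unbounded as $u\uparrow0$. Thus in
Corollary~\ref{C: Tubes} it matters that $\M$ is defined on the compact space $X$.
\item Over $\mathbb Q_p$ the trivial connection on the closed unit disc has
infinite-dimensional $H^1$, while its overconvergent $H^1$ vanishes. So neither
Theorem~\ref{T: Main} nor Corollary~\ref{C: Dagger} extends to positive residue
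characteristic.
\end{enumerate}
\end{examples}

\end{document}
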